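\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\newcommand{\op}{\operatorname}
\newcommand{\DC}{\mathbb{C}}
\newcommand{\DZ}{\mathbb{Z}}
\newcommand{\DQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_{\op{m}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Derb}{\op{Der}^{\op{b}}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\RHom}{\op{RHom}}
\newcommand{\Ch}{\op{Ch}}
\newcommand{\ind}{\op{ind}}
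\newcommand{\res}{\op{res}}
\newcommand{\eu}{\op{eu}}

\begin{document}
\title[Graded category $\cO$ for Higgs branches]{Mixed geometry and graded category \texorpdfstring{$\cO$}{O} for Higgs branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F10, 16S37, 17B10, 53D55}
\keywords{category $\cO$, Koszul rings, symplectic resolutions, mixed geometry}

\begin{abstract}
Braden, Licata, Proudfoot and Webster conjectured that category $\cO$ of a quantized conical symplectic resolution is governed by a Koszul ring. We prove this for every resolution obtained by Hamiltonian reduction from the cotangent bundle of a representation of a reductive group, and for every value of the reduction parameter. In particular, the conjecture holds for quantized Nakajima quiver varieties at all parameters. For rational parameters we embed derived category $\cO$ into the equivariant derived category of the representation, with image consisting of complexes of geometric origin. Extensions from standard to simple objects are then read off from hyperbolic restrictions of intersection complexes. The purity of these restrictions takes over the role that pointwise purity plays on flag varieties.
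\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Beilinson and Ginzburg \cite{BGi} proposed that category $\cO$ has a hidden grading coming from the weights of mixed geometry, and that this grading makes it the module category of a Koszul ring. For semisimple Lie algebras this was proved in \cite{BGSo}. The motivic treatment by Soergel and Wendt \cite{SW} isolates what is needed from geometry: a stratification by affine spaces, which supplies the standard objects, and pointwise purity along the strata.

Braden, Licata, Proudfoot and Webster \cite{BLPW} attached a category $\cO$ to any quantized conical symplectic resolution with a Hamiltonian $\Gm$-action having finitely many fixed points. The cotangent bundle of a flag variety gives back the classical case. They conjectured that all these categories are Koszul. The objects are now microlocal, so they have no stalks and no evident weights. In this paper we find substitutes for both, and prove the conjecture, for Higgs branches. These are the resolutions arising as Hamiltonian reductions of $T^*V$, for $V$ a representation of a reductive group.

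Here is how this relates to earlier work. Hypertoric varieties, where the group is a torus, are treated in \cite{hyper}. The closest results are those of Webster \cite{We1,We2}. For integral parameters he compares category $\cO$ of a Higgs branch with the extension algebra of an explicit family of direct images, which he computes diagrammatically. This yields Koszulity for quiver varieties and hypertoric varieties. For quiver varieties at non-integral parameters, the main case known is that of cyclotomic rational Cherednik algebras, which was settled by means of categorical actions \cite{SVV,RSVV,Lo3,We3}. Losev \cite{Lo2} obtains graded versions of category $\cO$ in wide generality from reduction modulo $p$, but these gradings are not known to be positive in general. To our knowledge, Koszulity was open both for general quiver varieties at non-integral parameters and for general Higgs branches at any parameter.

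Several of our tools are borrowed. Induction and restriction along cocharacters go back to Lusztig \cite{Lu}. Their use in describing modules over a Hamiltonian reduction is due to Zheng \cite{Zh}, Webster \cite{We1} and McGerty--Nevins \cite{MN2}. The purity theorem we apply is Braden's \cite{Br}.

\subsection{Koszul rings}

Let $G$ be a connected complex reductive group, $V$ a representation and $\theta$ a character of $G$. Let $\mu$ be the moment map on $W=T^*V$. Suppose that $G$ acts freely on the $\theta$-semistable locus $\mu^{-1}(0)^{\op{ss}}$, and that
$$X=\mu^{-1}(0)^{\op{ss}}/G$$
is a conical symplectic resolution for the dilation action on $W$. We then call $X$ a {\bf Higgs branch}. Let $\nu:\Gm\to\op{GL}(V)$ commute with $G$ and have a finite set $I$ of fixed points on $X$. Every $\lambda\in\op{X}^*(G)\otimes\DC$ gives a quantization of $X$, and with it the geometric category $\cO_\lambda$ of \cite{BLPW}. This is a highest weight category with simple, standard and costandard objects $L_p$, $\Delta_p$, $\nabla_p$ for $p\in I$.

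A positively graded quasi-hereditary ring is called {\bf standard Koszul} if its left and right standard modules have linear projective resolutions. Such a ring is Koszul, and its Koszul dual is again quasi-hereditary \cite{ADL}.

\begin{mainthm}\label{main1}
Let $X$ be a Higgs branch and $\nu$ as above.
\begin{enumerate}
\item For every $\lambda$, the category $\cO_\lambda$ is equivalent to the category of finite dimensional modules over a finite dimensional Koszul ring.
\item If $\lambda$ is rational, this ring is standard Koszul.
\end{enumerate}
\end{mainthm}

The theorem applies to Nakajima varieties of arbitrary quivers, with or without loops. Its proof uses no categorical actions and no presentation of any extension algebra.

\subsection{Sheaves of geometric origin}

Let $\lambda$ be rational, and replace $G$ by a finite covering on which $\lambda$ is a character. Then $\cO_\lambda$ is a subquotient of the category of $G$-equivariant $D$-modules on $V$, and each $L_q$ comes from a unique simple $D$-module $\tilde L_q$. A fixed point $p$ determines a cocharacter $\beta$ of $G\times\Gm$. With it come a hyperbolic restriction functor $\res_\beta$ to the fixed subspace $V^\beta$ and a simple $D$-module $S_p$ on $V^\beta$.

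\begin{mainthm}\label{main2}
Let $\lambda$ be rational.
\begin{enumerate}
\item There is a fully faithful functor from $\Derb(\cO_\lambda)$ to the equivariant derived category of $D$-modules on $V$. The complexes in its image have regular holonomic cohomology, with all composition factors of geometric origin.
\item There are integers $d_p$ such that
$$\dim\Ext^i_{\cO_\lambda}(\Delta_p,L_q)=[\,\op{H}^{i+d_p}(\res_\beta\tilde L_q):S_p\,].$$
\item The Koszul dual ring is a quotient of the equivariant extension algebra of $\bigoplus_q\tilde L_q$.
\end{enumerate}
\end{mainthm}

Since $[L_q]=\sum_{p,i}(-1)^i\dim\Ext^i(\Delta_p,L_q)\,[\nabla_p]$, part (2) is a character formula of Kazhdan--Lusztig type. In it the multiplicity of $S_p$ in a hyperbolic restriction replaces the stalk along a Schubert cell.

The main new step is Proposition \ref{prop:geom}. Suppose a Hamiltonian reduction is a finite set. We show that the equivariant $D$-module corepresenting the reduction functor is then regular holonomic of geometric origin, even though the group may have infinitely many orbits. The standard objects are induced from such modules. This is how weights enter category $\cO$.

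\subsection{Koszul duality remarks}

Symplectic duality predicts that the Koszul dual of $\cO_\lambda$ is a category $\cO$ for a Coulomb branch, see \cite{BLPW,We2}. We do not prove this. Nor do we settle the conjecture of \cite{BLPW} for resolutions which are not Higgs branches. Finally, our grading is defined by generalized eigenspaces of Frobenius rather than by motives as in \cite{SW}. No semisimplicity of Frobenius is required.

\subsection{Structure of the paper}

Section \ref{sec:rec} collects the known results on quantized reductions that we use. Section \ref{sec:fix} describes the fixed points, and Section \ref{sec:ind} studies induction and restriction. Geometric origin is established in Section \ref{sec:geom}. The standard objects are constructed in Section \ref{sec:std}, and the weight argument is carried out in Section \ref{sec:wt}. Appendix \ref{sec:irr} passes from rational to arbitrary parameters.

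\subsection{Conventions}

Varieties and vector spaces are complex. Limits under a cocharacter are taken for $t\to0$. Equivariant $D$-modules are strongly equivariant. Outside the introduction and the appendix, $\lambda$ is rational.

\section{Quantized Higgs branches (d'apr\`es Braden--Licata--Proudfoot--Webster, McGerty--Nevins, \dots)}\label{sec:rec}

In this section we fix notation and state the results on which the paper builds.

\begin{para}
A point of $W=V\oplus V^*$ is {\bf semistable} if some polynomial $f$ does not vanish there, where $f(gw)=\theta(g)^mf(w)$ for some $m>0$. We call such $f$ {\bf semi-invariants}. For $p\in I$, let $X_p^+$ be the set of points of $X$ with limit $p$ under $\nu$, and put $X^+=\bigsqcup_p X_p^+$. We give $I$ the partial order generated by $q\leq p$ for $q\in\overline{X_p^+}$.

We replace $G$ by a connected finite covering on which $\lambda$ is a character, and denote the kernel by $Z$. So it is now $G/Z$ that acts freely. We may replace $\nu$ by a positive power without changing $\cO_\lambda$.
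\end{para}

\begin{para}
Let $D$ be the ring of differential operators on $V$, with the Bernstein filtration. Let $\cM$ be the category of $G$-equivariant $D$-modules on which $Z$ acts by $\lambda^{-1}$. A finitely generated $M\in\cM$ has a characteristic variety $\Ch M\subset\mu^{-1}(0)$. We call $M$ {\bf unstable} if $\Ch M$ has no semistable point. We call $M$ {\bf monodromic} if the vector field $\eu\in D$ generating $\nu$ acts locally finitely on it.

For $\chi=\lambda+n\theta$ consider the exact functor
$$\pi M=(M\otimes\chi)^G .$$
It is corepresented by the projective object $Q=D\otimes_{\op{U}(\mathfrak g)}\DC_{-\chi}$ and takes values in modules over $A=\op{End}(Q)^{\op{op}}$. Passing to the associated graded module shows that $M$ is unstable if and only if $(M\otimes(\lambda+n\theta))^G=0$ for all large $n$. Hence the order filtration on $D$ leads to the same unstable modules.
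\end{para}

\begin{theorem}\label{thm:loc}
Let $n$ be large. Then $\pi$ induces an equivalence from the category of finitely generated objects of $\cM$, modulo the unstable ones, to the category $A\op{-mod}$ of finitely generated $A$-modules. The latter is equivalent to the category of coherent modules over the quantization of $X$, and the support of $\pi M$ in $X$ is $(\Ch M)^{\op{ss}}/G$. The ring $A$ has finite global dimension. The same holds when the reduction $X$ is a finite set, and then $A=\DC[X]$.
\end{theorem}

This combines three known facts. Microlocalization to $X$ is the quotient by the unstable modules, see \cite[Section 5]{BPW} and \cite[Section 2]{BL}. For large $n$ the functor $\pi$ kills unstable modules, and therefore computes global sections on $X$ \cite[Theorems 1.1 and 1.2]{MN1}. For large $n$ global sections are an equivalence \cite[Corollary B.1]{BPW}.

\begin{theorem}[{\cite[Sections 3 and 5, and the appendix by Losev]{BLPW}}]\label{thm:hw}
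Let $n$ be large. Then $\cO_\lambda$ is equivalent to the Serre subcategory $\cO\subset A\op{-mod}$ of modules with support in $X^+$ on which $\eu$ acts locally finitely. Moreover:
\begin{enumerate}
\item $\cO$ is a highest weight category with poset $I$;
\item the support of $L_p$ contains $X_p^+$ and is contained in $\bigcup_{q\leq p}X_q^+$;
\item the functor $\Derb(\cO)\to\Derb(A\op{-mod})$ is fully faithful.
\end{enumerate}
\end{theorem}

We fix $n$ large enough for these theorems to apply to $X$ and to the finitely many smaller reductions of Section \ref{sec:fix}. Let $\cC$ be the equivariant derived category with heart $\cM$. It is a direct factor of the derived category of $D$-modules on the stack $V/G$.

\begin{lemma}\label{lem:adj}
The functor $\pi:\cC\to\op{Der}(A)$ has a fully faithful left adjoint $\pi_!$. For $M\in\Derb(\cO)$, the complex $\pi_!M$ is bounded, with finitely generated monodromic cohomology.
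\end{lemma}

\begin{proof}
On $\cC$ the functor $\pi$ is corepresented by an object $\mathbf Q$ whose underlying complex is the Chevalley--Eilenberg complex $D\otimes^{\op{L}}_{\op{U}(\mathfrak g)}\DC_{-\chi}$. Its associated graded is the Koszul complex of $\mu$. Since the action on $\mu^{-1}(0)^{\op{ss}}$ is locally free, $\mu$ is a submersion there. So $\op{H}^j\mathbf Q$ is unstable for $j\neq0$, and $\RHom(\mathbf Q,\mathbf Q)=\pi\mathbf Q$ is $A$ in degree zero. Hence $\pi_!=\mathbf Q\otimes^{\op{L}}_A(-)$ is a fully faithful left adjoint. Boundedness and finite generation hold because $A$ has finite global dimension.

Each $\op{H}^j\mathbf Q$ is a $D$-$A$-bimodule graded by the commutator with $\eu$. A module $M\in\cO$ is graded by the generalized eigenvalues of $\eu$, and $\eu$ differs from the degree operator by a nilpotent endomorphism of $M$. The same then holds for $\op{Tor}^A_i(\op{H}^j\mathbf Q,M)$, so these modules are monodromic.
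\end{proof}

\section{Fixed points and Levi subgroups}\label{sec:fix}

In this section we express the fixed points as Hamiltonian reductions for Levi subgroups.

\begin{para}
A {\bf lift} of $\nu$ is a cocharacter $\beta(t)=\gamma(t)\nu(t)$ with $\gamma$ a cocharacter of $G$. We put $\langle\theta,\beta\rangle=\langle\theta,\gamma\rangle$. Let $w\in\mu^{-1}(0)^{\op{ss}}$ represent a fixed point $p$. Since $G/Z$ acts freely, there is a unique lift fixing $w$, once $\nu$ has been replaced by a suitable power. Its conjugacy class depends only on $p$, and we call
$$h(p)=\langle\theta,\beta\rangle$$
the {\bf height} of $p$. Up to sign, this is the weight of $\nu$ on the fibre at $p$ of the ample line bundle given by $\theta$. As usual for a Bia{\l}ynicki-Birula decomposition, $q<p$ implies $h(q)<h(p)$. From now on we order $I$ by height. This refinement does not change the standard and costandard objects.

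A lift $\beta$ determines a Levi subgroup $G_\beta$, a parabolic subgroup $P_\beta$, and subspaces $V_0$, $V_{>0}$, $V_{\geq0}$, \dots\ of $V$ according to the sign of the weights. We use the same notation for $W$, so that $W_0=T^*V_0$. For $w\in W_{\geq0}$ we write $w_0\in W_0$ for its limit. Let $I_\beta\subset I$ be the set of fixed points having a representative in $W_0$.
\end{para}

\begin{lemma}\label{lem:levi}
A point of $W_0$ is semistable for $G_\beta$ if and only if it is semistable for $G$. The reduction of $W_0$ by $G_\beta$ is the finite set $I_\beta$.
\end{lemma}

\begin{proof}
Semi-invariants for $G$ restrict to semi-invariants for $G_\beta$, which gives one implication. Let $w\in W_0$ be unstable for $G$. Kempf \cite{Ke} attaches to $w$ a canonical parabolic subgroup, every maximal torus of which contains a destabilizing cocharacter. This parabolic is normalized by $\beta$, so it contains the image of $\gamma$. A maximal torus of it containing this image lies in $G_\beta$. Thus $w$ is unstable for $G_\beta$.

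On $W_0$ the map $\mu$ has values in $\mathfrak g_\beta^*$, and it is the moment map for $G_\beta$. If $w$ and $gw$ are semistable points of $\mu^{-1}(0)\cap W_0$, uniqueness of the lift fixing $w$ forces $g\in G_\beta$. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:height}
Let $w\in\mu^{-1}(0)^{\op{ss}}\cap W_{\geq0}$. Then its image $[w]\in X$ lies in $X_q^+$ for some $q$ with $h(q)\leq\langle\theta,\beta\rangle$. If equality holds, then $w_0$ is semistable and represents $q$.
\end{lemma}

\begin{proof}
Every $G$-invariant polynomial has a limit along $\nu(t)w$. As $X$ is projective over the affine quotient, $[w]$ has a limit $q$. Choose a semi-invariant $f$ of weight $\theta^m$ which is homogeneous for $\nu$ and does not vanish at $q$. Its degree for $\nu$ is $-mh(q)$. Also $f(w)\neq0$, because the locus $f\neq0$ is open and $\nu$-stable. Therefore
$$f(\beta(t)w)=t^{m(\langle\theta,\beta\rangle-h(q))}f(w).$$
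The left side tends to $f(w_0)$, so the exponent is not negative. If it is zero, then $f(w_0)\neq0$, and $[w_0]$ is the limit of $[w]$.
\end{proof}

\begin{para}\label{par:Qp}
We write $D_0$, $\cM_\beta$, $\cC_\beta$, $\pi_\beta$ for the objects of Section \ref{sec:rec} attached to $(G_\beta,V_0,\theta,\chi)$. By Theorem \ref{thm:loc} and Lemma \ref{lem:levi}, the corresponding ring is $\DC[I_\beta]$. So $\pi_\beta$ is a direct sum of exact functors $\pi_p$, for $p\in I_\beta$, with values in vector spaces. For finitely generated $F$ we have $\pi_pF\neq0$ if and only if $\Ch F$ contains the $G_\beta$-orbit representing $p$.

The first paragraph of the proof of Lemma \ref{lem:adj} applies here as well. It shows that $\pi_p$ is corepresented on $\cC_\beta$ by a bounded complex $\mathbf Q_p$ with finitely generated cohomology, and that $\pi_\beta\mathbf Q_p=\pi_p\mathbf Q_p=\DC$. On $\cM_\beta$ it is corepresented by the projective object $Q_p=\op{H}^0\mathbf Q_p$. Every proper submodule of $Q_p$ is killed by $\pi_p$. Hence $Q_p$ has a unique maximal submodule $K_p$, and $S_p=Q_p/K_p$ is the only simple module not killed by $\pi_p$.
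\end{para}

\section{Induction and restriction}\label{sec:ind}

In this section we estimate characteristic varieties and prove a Mackey formula. For any cocharacter $\beta$ of $G\times\Gm$ we have maps of stacks
$$V_0/G_\beta\xleftarrow{\;b\;}V_{\geq0}/P_\beta\xrightarrow{\;a\;}V/G .$$
The map $a$ is proper. The map $b$ is smooth, and its fibres are affine spaces modulo unipotent groups. We put $\res_\beta=b_*a^!$. Its left adjoint $\ind_\beta$ is a shift of $a_*b^!$.

The map $V_{\geq0}/G_\beta\to V_{\geq0}/P_\beta$ has affine spaces as fibres. So, up to a shift, the complex underlying $\res_\beta M$ is the hyperbolic restriction of $M$: the $!$-restriction to $V_{\geq0}$ followed by the direct image to $V_0$. Concretely, it is the Koszul complex of $M$ for the linear coordinates of $V_{<0}$ and the constant vector fields along $V_{>0}$. The symbols of these operators cut out $W_{\geq0}$.

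\begin{proposition}\label{prop:est}
\begin{enumerate}
\item Let $F\in\cC_\beta$ be bounded with finitely generated cohomology. Then so is $\ind_\beta F$, and
$$\Ch(\ind_\beta F)\subset G\cdot\{w\in W_{\geq0}\mid w_0\in\Ch F\}.$$
If $\beta$ is a lift of $\nu$, then $\ind_\beta F$ is $\nu$-equivariant.
\item Let $\beta$ be a lift and let $M\in\cM$ be finitely generated and monodromic. Then each $\op{H}^j(\res_\beta M)$ is a direct sum of finitely generated modules with characteristic variety in $\Ch M\cap W_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume that $F$ is a module. Let $F'$ be the $P_\beta$-equivariant module on $V$ obtained by pulling $F$ back to $V_{\geq0}$ and extending by zero. Its characteristic variety is the set in braces. The complex $\ind_\beta F$ is computed by the relative de Rham complex, along $G/P_\beta$, of the homogeneous sheaf with fibre $F'$.

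Filter this complex by a $P_\beta$-stable good filtration of $F'$, shifted by two for each form degree. The graded differential is then multiplication by the moment map. We obtain a complex of coherent sheaves on $G\times^{P_\beta}W$ supported on $G\times^{P_\beta}\Ch F'$. As $G\times^{P_\beta}W\to W$ is proper, finite generation and the estimate follow.

If $\beta$ is a lift, it acts trivially on $V_0$, so $F$ is equivariant for $G_\beta\times\beta(\Gm)$. Thus the induction can be carried out for $G\times\Gm$.

(2) The vector field generating $\beta$ acts locally finitely on $M$ and commutes with $D_0$ and $G_\beta$. Its generalized eigenspaces grade $M$, and the Koszul complex becomes a direct sum of homogeneous subcomplexes. Choose a good filtration of $M$ by graded subspaces.

The Koszul cohomology of $\op{gr}M$ is a finitely generated graded $\DC[W_{\geq0}]$-module supported on $\Ch M\cap W_{\geq0}$. Each homogeneous component of it is finitely generated over $\DC[W_0]$. This component is supported on the set of limits of points of $\Ch M\cap W_{\geq0}$. That set lies in $\Ch M$, which is closed and $\beta$-stable. Finally, the associated graded of a homogeneous component of $\op{H}^j(\res_\beta M)$ is a subquotient of such a component.
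\end{proof}

\begin{proposition}\label{prop:mackey}
Let $\beta$ be a lift and let $F\in\cC_\beta$ be bounded with holonomic cohomology. Then $\pi_\beta\res_\beta\ind_\beta F$ is isomorphic to a shift of $\pi_\beta F$.
\end{proposition}

\begin{proof}
By base change, $\res_\beta\ind_\beta$ is given by pull-back and direct image through the fibre product of $V_{\geq0}/P_\beta$ with itself over $V/G$. This stack is stratified by the double cosets of $P_\beta$ in $G$.

Fix a maximal torus of $G_\beta$. A double coset is represented by a Weyl group conjugate $\beta'$ of $\beta$. Its stratum is $V_{\beta\geq0,\beta'\geq0}/(P_\beta\cap P_{\beta'})$. The stratum maps to the fibre product of
$$V_{\beta=0,\beta'\geq0}/(G_\beta\cap P_{\beta'})\quad\text{and}\quad V_{\beta\geq0,\beta'=0}/(P_\beta\cap G_{\beta'})$$
over $V_{\beta=0,\beta'=0}/(G_\beta\cap G_{\beta'})$. The fibres of this map are the space $V_{\beta>0,\beta'>0}$ modulo a unipotent group, so pull-back followed by direct image along it is a shift. By base change again, the stratum contributes a holonomic complex which is induced, for the group $G_\beta$ acting on $V_0$, along $\beta'$. The trivial double coset has $\beta'=\beta$ and contributes a shift of $F$.

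For any other double coset, $\beta'$ acts on $V_0$ and on $G_\beta$ as the nonzero cocharacter $\delta=\beta'-\beta$ of $G_\beta$. Since $\theta$ is invariant under the Weyl group, $\langle\theta,\delta\rangle=0$. Suppose a semistable point of $\mu^{-1}(0)\cap W_0$ had a limit under $\delta$. Semi-invariants are constant along $\delta$, so this limit would be a semistable point fixed by $\delta$. This contradicts freeness. By Proposition \ref{prop:est}(1) the contribution is therefore unstable, and $\pi_\beta$ kills it.
\end{proof}

\section{Geometric origin for isolated points}\label{sec:geom}

In this section we show that the complexes $\mathbf Q_p$ belong to mixed geometry.

\begin{definition}
A bounded complex of $D$-modules is {\bf geometric} if its cohomology modules are regular holonomic and their composition factors correspond to simple perverse sheaves of geometric origin in the sense of \cite[6.2.4]{BBD}. An equivariant complex is geometric if its underlying complex is.
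\end{definition}

Geometric complexes are stable under direct and inverse images, duality, cones, and subquotients of cohomology modules. In particular they are preserved by $\ind_\beta$ and $\res_\beta$.

\begin{proposition}\label{prop:geom}
For every $p\in I_\beta$, the complex $\mathbf Q_p$ is geometric.
\end{proposition}

\begin{proof}
Let $\op{Av}$ be the right adjoint of the functor forgetting $G_\beta$-equivariance. Up to a shift, it is the direct image of $\cO_{G_\beta}\boxtimes(-)$ along the action map. Apply it to $D_0$, keeping track of the right $D_0$-action. Adjunction gives an isomorphism of complexes of right $D_0$-modules
\begin{equation}\label{eq:dual}
\pi_p(\op{Av}D_0)\cong\RHom_{D_0}(\mathbf Q_p,D_0).
\end{equation}
The right side is the dual of $\mathbf Q_p$. So it suffices to show that the left side is geometric.

View $D_0$-bimodules as $D$-modules on $V_0\times V_0$. Then $D_0$ is the delta module of the diagonal. Hence $\op{Av}D_0$ is a shift of the direct image of the structure sheaf under
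$$G_\beta\times V_0\to V_0\times V_0,\qquad(g,v)\mapsto(gv,v).$$
In particular it is geometric. Its cohomology modules have finite length, and they are equivariant for the action on the first factor. Since $\pi_p$ is exact, it remains to prove the following claim. If $B$ is one of their composition factors, then the right $D_0$-module $E=\pi_pB$ is geometric.

Assume $E\neq0$. Evaluation is a nonzero map of bimodules $Q_p\otimes E\to B$, and hence is surjective. The image of $K_p\otimes E$ is a sub-bimodule killed by $\pi_p$. It is thus proper, and so it is zero. We obtain a surjection $S_p\otimes E\to B$. As $S_p$ is simple with endomorphism ring $\DC$, the kernel has the form $S_p\otimes E'$. Applying $\pi_p$ shows $E'=0$. Therefore
$$B\cong S_p\boxtimes E .$$
Because $B$ is holonomic and dimensions of characteristic varieties add, both factors are holonomic. Choose a point $v\in V_0$ at which $S_p$ has a nonzero derived fibre. Then $E$ is a direct summand of a cohomology module of the inverse image of $B$ on $\{v\}\times V_0$. Hence $E$ is geometric.
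\end{proof}

\section{Standard objects}\label{sec:std}

In this section we identify the functor $\RHom(\Delta_p,-)$ with a component of hyperbolic restriction. For $p\in I$ choose a lift $\beta$ with $p\in I_\beta$, and put
$$N_p=\ind_\beta\mathbf Q_p,\qquad r_p=\pi_p\circ\res_\beta=\RHom_{\cC}(N_p,-).$$
The complex $N_p$ is $\nu$-equivariant, and it is geometric by Proposition \ref{prop:geom}.

\begin{lemma}\label{lem:van}
Let $M\in\cM$ be finitely generated and monodromic. If $p$ is not in the support of $\pi M$, then $r_pM=0$.
\end{lemma}

\begin{proof}
The variety $\Ch M$ does not meet the orbit representing $p$. Now apply Proposition \ref{prop:est}(2) and \ref{par:Qp}.
\end{proof}

\begin{theorem}\label{thm:std}
There is an integer $d_p$ with $N_p\cong\pi_!\Delta_p[d_p]$. Consequently, for $M\in\cM$ with $\pi M\in\cO$, we have isomorphisms
$$\op{H}^{i+d_p}(r_pM)\cong\Ext^i_{\cO}(\Delta_p,\pi M).$$
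They are natural in $M$ and compatible with connecting homomorphisms.
\end{theorem}

\begin{proof}
The semistable part of $\Ch\mathbf Q_p$ is the orbit representing $p$. By Proposition \ref{prop:est}(1) and Lemma \ref{lem:height}, the cohomology of $\pi N_p$ is therefore supported on
$$X_p^+\cup\bigcup_{h(q)<h(p)}X_q^+ .$$
The operator $\eu$ acts locally finitely on it. By Theorem \ref{thm:hw}, $\pi N_p$ lies in $\Derb(\cO)$. Its composition factors are among $L_p$ and the $L_q$ with $h(q)<h(p)$.

Let $C$ be the cone of the counit $\pi_!\pi N_p\to N_p$. Then $\pi C=0$. By Lemma \ref{lem:adj}, $C$ is bounded with finitely generated monodromic cohomology. Lemma \ref{lem:van} gives $\RHom(N_p,C)=0$, and adjunction gives $\RHom(\pi_!\pi N_p,C)=0$. It follows that $\RHom(C,C)=0$, so $C=0$. Hence
\begin{equation}\label{eq:corep}
r_pM=\RHom_A(\pi N_p,\pi M)\qquad\text{for all }M\in\cC .
\end{equation}

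Let $h(q)<h(p)$. The module $M=\op{H}^0\pi_!L_q$ is monodromic, and $\pi M=L_q$ does not have $p$ in its support. By Lemma \ref{lem:van} and \eqref{eq:corep}, we get $\RHom(\pi N_p,L_q)=0$.

In the triangulated category generated by $L_p$ and these $L_q$, the left orthogonal of the $L_q$ is generated by the exceptional object $\Delta_p$. So $\pi N_p$ is a direct sum of shifts of $\Delta_p$. By \eqref{eq:corep} and Proposition \ref{prop:mackey},
$$\RHom_A(\pi N_p,\pi N_p)=\pi_p\res_\beta\ind_\beta\mathbf Q_p$$
has total dimension one. Thus there is exactly one summand. The last assertion follows from \eqref{eq:corep} and Theorem \ref{thm:hw}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(1) and (2)]
The standard objects generate $\Derb(\cO)$. So the fully faithful functor $\pi_!$ maps $\Derb(\cO)$ into the triangulated category generated by the $N_p$, which consists of geometric complexes. This is (1).

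The simple module $\tilde L_q$ with $\pi\tilde L_q=L_q$ is a composition factor of the cohomology of $N_q$. It is therefore geometric and $\nu$-equivariant. On modules of finite length, the dimension of $\pi_p$ is the multiplicity of $S_p$. So (2) is a special case of Theorem \ref{thm:std}.
\end{proof}

\section{Weights and Koszulity}\label{sec:wt}

In this section we let Frobenius act on $\cO$ and compute its weights on extension groups.

\begin{para}
Everything above also applies to the parameter $-\lambda$. We mark the resulting objects by a prime. Holonomic duality $\DD$ exchanges the holonomic modules in $\cM$ and in $\cM'$. It changes characteristic varieties by $(v,v^*)\mapsto(v,-v^*)$. This involution belongs to the connected group of separate dilations of $V$ and $V^*$. That group commutes with $G$ and $\nu$ and preserves $\mu^{-1}(0)$. Hence the involution preserves semistability and each $X_p^+$.

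Let $\Sigma$ be the finite set of composition factors of the cohomology of all $N_p$ and all $\DD N'_p$. Let $\cP\subset\cM$ be the Serre subcategory of modules of finite length with composition factors in $\Sigma$, and put $\cP'=\DD\cP$. The members of $\Sigma$ are geometric and $\nu$-equivariant, and $\pi$ maps them into $\cO$.
\end{para}

\begin{lemma}\label{lem:quot}
The functor $\pi$ identifies $\cO$ with the quotient of $\cP$ by its unstable objects, and likewise for $\cO'$ and $\cP'$. Duality induces an anti-equivalence $\cO\to\cO'$ which sends $L_p$ to $L'_p$ and $\nabla_p$ to $\Delta'_p$.
\end{lemma}

\begin{proof}
As $\cP$ is a Serre subcategory, its quotient embeds fully faithfully into the quotient of Theorem \ref{thm:loc}. Every $M\in\cO$ is the image of $\op{H}^0\pi_!M$, which lies in $\cP$ by Theorem \ref{thm:std}. This proves the first claim.

Duality preserves unstable modules, so it descends to the quotients. It matches $L_p$ with $L'_p$, because the support of a simple object determines its label. Both categories carry the same order on $I$, so costandard objects go to standard ones.
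\end{proof}

\begin{para}\label{par:frob}
For each of the finitely many lifts $\beta$ in use, consider the composition factors of the $Q_p$ for $p\in I_\beta$ and of the $\op{H}^j\res_\beta S$ for $S\in\Sigma$. They form a finite set of geometric simple modules. Let $\cP_\beta\subset\cM_\beta$ be the Serre subcategory they generate, and define $\cP'_\beta$ in the same way.

Our groups are connected. So all these categories are full subcategories of categories of ordinary perverse sheaves, and the functors $\op{H}^j\res_\beta$ are computed without equivariance. Fix an isomorphism $\DC\cong\overline{\DQ}_\ell$. By \cite[6.1 and 6.2]{BBD}, we may transport these categories to the reductions of $V$ and $V_0$ over the algebraic closure of a suitable finite field $\mathbb F$. This is compatible with duality and with hyperbolic restriction. After enlarging $\mathbb F$, each of the finitely many simple objects has a Weil structure that is pure of weight zero.

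Frobenius now gives autoequivalences $\Phi$ of $\cP$, $\cP'$, $\cP_\beta$ and $\cP'_\beta$. They fix the simple objects, and they commute with $\DD$ and with the $\delta$-functors $\op{H}^\bullet\res_\beta$. By Lemma \ref{lem:quot}, $\Phi$ descends to $\cO$ and $\cO'$.

We equip $L_q$ with the isomorphism $\Phi L_q\cong L_q$ coming from $\tilde L_q$. There are unique isomorphisms $\Phi\Delta_p\cong\Delta_p$ and $\Phi\nabla_p\cong\nabla_p$ compatible with the maps $\Delta_p\to L_p\to\nabla_p$. In this way $\Phi$ acts on extension groups between these objects. We say that such a group has {\bf weight} $i$ if all eigenvalues have absolute value $|\mathbb F|^{i/2}$.
\end{para}

\begin{proposition}\label{prop:pure}
The groups $\Ext^i_{\cO}(\Delta_p,L_q)$ and $\Ext^i_{\cO}(L_q,\nabla_p)$ have weight $i$.
\end{proposition}

\begin{proof}
The module $Q_p$ is the projective cover of $S_p$ in $\cP_\beta$. Hence there is an isomorphism $\Phi Q_p\cong Q_p$ compatible with the Weil structure of $S_p$. It makes the $\delta$-functor
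$$M\mapsto\op{H}^{i+d_p}(r_pM)=\Hom(Q_p,\op{H}^{i+d_p}\res_\beta M)$$
on $\cP$ invariant under $\Phi$.

By Theorem \ref{thm:std}, this $\delta$-functor descends to $\cO$, where it is $\Ext^i(\Delta_p,-)$. For $i=0$ its invariance amounts to an isomorphism $\Phi\Delta_p\cong\Delta_p$. That isomorphism is a scalar multiple of the one chosen in \ref{par:frob}. Since $\Ext^\bullet(\Delta_p,-)$ is a universal $\delta$-functor, the two actions of $\Phi$ on $\Ext^i(\Delta_p,L_q)$ differ by one scalar, which is independent of $i$ and $q$.

The perverse sheaf $\tilde L_q$ is pure of weight zero and equivariant for $\beta$. By Braden's theorem \cite[Theorem 8]{Br}, its hyperbolic restriction is pure. So $\op{H}^{i+d_p}\res_\beta\tilde L_q$ is pure of weight $i+c$, where $c$ depends only on $p$. By \cite[5.3.8]{BBD} it is geometrically semisimple. Therefore
$$\Hom(Q_p,\op{H}^{i+d_p}\res_\beta\tilde L_q)=\Hom(S_p,\op{H}^{i+d_p}\res_\beta\tilde L_q),$$
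and this space has weight $i+c$.

It follows that $\Ext^i(\Delta_p,L_q)$ has weight $i+c'$, with $c'$ independent of $i$ and $q$. Taking $i=0$ and $q=p$ gives $c'=0$. The second group equals $\Ext^i_{\cO'}(\Delta'_p,L'_q)$ by Lemma \ref{lem:quot}, and the same argument applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(2)]
Let $\Pi_q$ be the projective cover of $L_q$ in $\cO$, and put $R=\op{End}(\bigoplus_q\Pi_q)^{\op{op}}$. Choose isomorphisms $\Phi\Pi_q\cong\Pi_q$ lifting those of the $L_q$. They define an automorphism of $R$ which fixes the idempotents of the $\Pi_q$. Let $R_k$ be the sum of its generalized eigenspaces of weight $-k$. This is a ring grading, a priori by real numbers. The modules $L_p$, $\Delta_p$ and $\nabla_p$ become graded, with $L_p$ in degree zero.

If $h(p)\leq h(q)$, then $L_q$ is not a composition factor of the radical of $\Delta_p$. So $\Ext^1(L_p,L_q)$ embeds into $\Ext^1(\Delta_p,L_q)$. If $h(p)>h(q)$, it embeds dually into $\Ext^1(L_p,\nabla_q)$. In both cases it has weight one by Proposition \ref{prop:pure}. Thus $\op{rad}R/\op{rad}^2R$ lies in degree one. So $R$ is graded by the natural numbers, and $R_0$ is semisimple.

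Proposition \ref{prop:pure} now says that the $i$-th term of a minimal graded projective resolution of $\Delta_p$ is generated in degree $i$. It says the same for the right standard modules, which are the linear duals of the $\nabla_p$. Hence $R$ is standard Koszul, and it is Koszul by \cite[Theorem 1]{ADL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(3)]
The functor $\pi$ induces a ring homomorphism from the equivariant extension algebra of $\bigoplus\tilde L_q$ to that of $\bigoplus L_q$. The target is generated in degrees zero and one. So it suffices to prove surjectivity in degree one.

The module $\tilde\Pi_p=\op{H}^0\pi_!\Pi_p$ is the projective cover of $\tilde L_p$ in $\cP$. We have $\Hom(\tilde\Pi_q,\tilde\Pi_p)=\Hom(\Pi_q,\Pi_p)$. Groups $\Ext^1$ between simple objects of $\cP$ have weights at least one \cite[5.1.15]{BBD}. So $\Hom(\tilde\Pi_q,\op{rad}^2\tilde\Pi_p)$ has weights at most $-2$.

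The part of weight $-1$ of $\Hom(\Pi_q,\Pi_p)$ is dual to $\Ext^1_{\cO}(L_p,L_q)$. By the above, it injects into
$$\Hom(\tilde\Pi_q,\op{rad}\tilde\Pi_p/\op{rad}^2\tilde\Pi_p)=\Ext^1_{\cP}(\tilde L_p,\tilde L_q)^* .$$
Dualizing gives the required surjectivity.
\end{proof}

\appendix

\section{Irrational parameters}\label{sec:irr}

We deduce Theorem \ref{main1}(1) from the rational case. The argument rests on the fact that $\cO_\lambda$ depends only on $\lambda$ modulo $\op{X}^*(G)$, together with a description of $\cO_\lambda$ in algebraic families.

\begin{para}\label{par:fam}
Let $\lambda$ be arbitrary, and replace it by $\lambda+n\theta$ for large $n$. Let $\mathfrak p$ be the smallest affine subspace defined over $\DQ$ that contains $\lambda$. The global sections $A_\kappa$ of the quantizations with parameter $\kappa\in\mathfrak p$ are the fibres of a $\DC[\mathfrak p]$-algebra $\mathbf A$. It is graded by the commutator with $\eu$.

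We choose the sign of $\eu$ so that the algebraic category $\cO^{\op{a}}_\kappa$ consists of the finitely generated $A_\kappa$-modules on which $\eu$ acts locally finitely, with eigenvalues bounded above. We use the following facts from \cite[Sections 3 and 5.1]{BLPW}, \cite[Sections 4 and 5]{Lo1} and \cite{MN1}.
\begin{enumerate}
\item For every $k\geq0$, the graded components of $\mathbf A/\mathbf A\mathbf A_{>k}$ are finitely generated over $\DC[\mathfrak p]$.
\item The simple objects of $\cO^{\op{a}}_\kappa$ correspond, through their highest weight spaces, to the simple modules over the fibre of $\mathbf B=(\mathbf A/\mathbf A\mathbf A_{>0})_0$. There is a homomorphism $\mathbf B\to\DC[\mathfrak p]^I$ which is an isomorphism at $\lambda$, and hence on a Zariski open neighbourhood $U$ of $\lambda$. It sends $\eu$ to a tuple of affine linear functions $c_p$ with rational coefficients.
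\item Global sections give an exact quotient functor $\cO_\kappa\to\cO^{\op{a}}_\kappa$, provided that each of finitely many rational affine linear functions of $\kappa$ avoids a certain subset of $\frac1N\DZ$. Here $N$ is a fixed integer, and this condition holds at $\lambda$.
\end{enumerate}
\end{para}

\begin{proof}[Proof of Theorem \ref{main1}(1)]
Consider the functions in \ref{par:fam}(3) together with the differences $c_p-c_q$. Call $\kappa\in U$ {\bf plain} if each of them that is not constant on $\mathfrak p$ takes at $\kappa$ a value outside $\frac1N\DZ$. The plain rational points are Zariski dense in $\mathfrak p$. By minimality of $\mathfrak p$, every point of $U\cap(\lambda+\op{X}^*(G))$ is plain, and these points are Zariski dense as well.

For plain $\kappa$, the quotient functor $\cO_\kappa\to\cO^{\op{a}}_\kappa$ relates two categories with $|I|$ simple objects. It is therefore an equivalence. Call $p$ and $q$ linked if $c_p-c_q$ is a constant integer. For plain $\kappa$, the eigenvalues of $\eu$ modulo $\DZ$ split $\cO^{\op{a}}_\kappa$ into summands indexed by the linkage classes.

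Fix a class. Its functions $c_p$ have the form $c-i$ with $0\leq i\leq m$, where $c$ is the largest of them. By \ref{par:fam}(1), there is an $e$ such that $\eu$ satisfies a monic equation of degree $e$ on $(\mathbf A/\mathbf A\mathbf A_{>i})_0$ for all $i\leq m$. Put
$$\mathbf P_i=\mathbf A/\big(\mathbf A\mathbf A_{>i}+\mathbf A(\eu-c+i)^e\big),\qquad0\leq i\leq m .$$
For plain $\kappa$, the fibre of $\mathbf P_i$ belongs to our summand. On that summand it corepresents the generalized eigenspace of $\eu$ for the eigenvalue $c(\kappa)-i$. These functors are exact and jointly detect all simple objects. So the fibres of the $\mathbf P_i$ form a projective generator.

The elements of degree $i-j$ in $\mathbf P_i$ define homomorphisms $\mathbf P_j\to\mathbf P_i$. They make $\mathbf R=\bigoplus_{i,j}(\mathbf P_i)_{i-j}$ into a $\DC[\mathfrak p]$-algebra which is finitely generated as a module. For plain $\kappa$, its fibre $\mathbf R_\kappa$ is the endomorphism ring of the projective generator.

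Consider the following condition on $\kappa$: the basic algebra of $\mathbf R_\kappa$ admits a positive grading for which the simple modules have linear projective resolutions of length at most $2|I|$. Only vector spaces of bounded dimension are involved. So by Chevalley's theorem the condition defines a constructible subset of $\mathfrak p$.

A highest weight category with $|I|$ simple objects has global dimension at most $2|I|$. Hence, by Theorem \ref{main1}(2), this subset contains all plain rational points. It therefore contains a dense open subset of $\mathfrak p$. Intersecting over the linkage classes, we find a plain $\kappa\in\lambda+\op{X}^*(G)$ for which $\cO_\kappa$ is governed by a Koszul ring. Since $\cO_\kappa$ is equivalent to $\cO_\lambda$, the theorem follows.
\end{proof}

\begin{thebibliography}{BLPW16}

\bibitem[ADL03]{ADL} I.~\'Agoston, V.~Dlab and E.~Luk\'acs, \emph{Quasi-hereditary extension algebras}, Algebr. Represent. Theory \textbf{6} (2003).

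\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BG86]{BGi} A.~Beilinson and V.~Ginzburg, \emph{Mixed categories, Ext-duality and representations (results and conjectures)}, preprint, 1986.

\bibitem[BGS96]{BGSo} A.~Beilinson, V.~Ginzburg and W.~Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem[BL21]{BL} R.~Bezrukavnikov and I.~Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. \textbf{223} (2021).

\bibitem[BLPW12]{hyper} T.~Braden, A.~Licata, N.~Proudfoot and B.~Webster, \emph{Hypertoric category $\cO$}, Adv. Math. \textbf{231} (2012).

\bibitem[BLPW16]{BLPW} T.~Braden, A.~Licata, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions II: category $\cO$ and symplectic duality}, with an appendix by I.~Losev, Ast\'erisque \textbf{384} (2016).

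\bibitem[BPW16]{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}, Ast\'erisque \textbf{384} (2016).

\bibitem[Bra03]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).

\bibitem[Kem78]{Ke} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[Los16]{Lo3} I.~Losev, \emph{Proof of Varagnolo--Vasserot conjecture on cyclotomic categories $\cO$}, Selecta Math. \textbf{22} (2016).

\bibitem[Los17a]{Lo1} I.~Losev, \emph{On categories $\cO$ for quantized symplectic resolutions}, Compos. Math. \textbf{153} (2017).

\bibitem[Los17b]{Lo2} I.~Losev, \emph{On modular categories $\cO$ for quantized symplectic resolutions}, arXiv:1712.07726.

\bibitem[Lus91]{Lu} G.~Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991).

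\bibitem[MN14]{MN2} K.~McGerty and T.~Nevins, \emph{Morse decomposition for D-module categories on stacks}, arXiv:1402.7365.

\bibitem[MN16]{MN1} K.~McGerty and T.~Nevins, \emph{Compatibility of t-structures for quantum symplectic resolutions}, Duke Math. J. \textbf{165} (2016).

\bibitem[RSVV16]{RSVV} R.~Rouquier, P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{Categorifications and cyclotomic rational double affine Hecke algebras}, Invent. Math. \textbf{204} (2016).

\bibitem[SVV14]{SVV} P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{Koszul duality of affine Kac--Moody algebras and cyclotomic rational double affine Hecke algebras}, Adv. Math. \textbf{262} (2014).

\bibitem[SW18]{SW} W.~Soergel and M.~Wendt, \emph{Perverse motives and graded derived category $\cO$}, J. Inst. Math. Jussieu \textbf{17} (2018).

\bibitem[Web16]{We2} B.~Webster, \emph{Koszul duality between Higgs and Coulomb categories $\cO$}, arXiv:1611.06541.

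\bibitem[Web17a]{We1} B.~Webster, \emph{On generalized category $\cO$ for a quiver variety}, Math. Ann. \textbf{368} (2017).

\bibitem[Web17b]{We3} B.~Webster, \emph{Rouquier's conjecture and diagrammatic algebra}, Forum Math. Sigma \textbf{5} (2017).

\bibitem[Zhe14]{Zh} H.~Zheng, \emph{Categorification of integrable representations of quantum groups}, Acta Math. Sin. (Engl. Ser.) \textbf{30} (2014).

\end{thebibliography}
\end{document}
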